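\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Coupled systems and rectifiability]{The maximum principle for coupled elliptic systems and rectifiability of planar boundaries}
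\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the quasidisks in which a coupled second order elliptic system with constant coefficients can satisfy the weak (Agmon--Miranda) maximum principle. A system is coupled if it does not split into real scalar equations; the Lam\'e system and equations with genuinely complex coefficients are the basic examples. We prove the following:
\begin{enumerate}
\item A quasidisk satisfies the weak maximum principle for some coupled system if and only if it is a Bishop--Jones domain, that is, it has interior big pieces of chord-arc domains. The same condition characterizes the quasidisks in which the classical Dirichlet problem is well posed for some coupled system.
\item If the maximum principle for a coupled system holds at a single point of a quasidisk, then, after a linear change of variables, harmonic measure is rectifiable.
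\item In every bounded Bishop--Jones domain, the maximum principle holds for all systems sufficiently close to the Laplacian.
\end{enumerate}
The first two results need no symmetry or strong ellipticity, and the number of equations is arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the geometry that the maximum principle imposes on a planar domain when the Laplacian is replaced by an elliptic system. We consider
\[
L=L_{11}\partial_x^2+L_{12}\partial_x\partial_y+L_{22}\partial_y^2 ,
\]
where the $L_{ij}$ are constant real $M\times M$ matrices and
$\det(L_{11}\xi_1^2+L_{12}\xi_1\xi_2+L_{22}\xi_2^2)\ne0$ for $\xi\in\R^2\setminus\{0\}$. We ask in which bounded domains $\Omega$ the solutions of $Lu=0$ satisfy
\begin{equation}\label{eq:MP}
|u(z_0)|\le K\max_{\partial\Omega}|u|
\end{equation}
for all $z_0\in\Omega$, with a constant $K$ independent of $u$ and $z_0$.

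For a real scalar equation, \eqref{eq:MP} holds in every domain with $K=1$. For systems the constant $1$ is exceptional; see Kresin and Maz'ya \cite{KM20}. Estimates of the type \eqref{eq:MP} in smooth domains go back to Miranda \cite{Mi58} and Agmon \cite{Ag60} for higher order equations, and to Fichera \cite{Fi61} for elasticity. In three-dimensional Lipschitz domains they were proved by Dahlberg and Kenig \cite{DK90} for the Lam\'e system and by Pipher and Verchota \cite{PV93} for the bilaplacian. For higher order equations, the question of general domains goes back to Problem 4.3 in the book of Ne\v cas; see the account in \cite{BM15}.

In the plane, \eqref{eq:MP} is closely tied to the Dirichlet problem with continuous data. By Lebesgue's theorem, this problem is solvable for the Laplacian in every bounded simply connected domain. For strongly elliptic systems of two equations, Verchota and Vogel \cite{VV97} solved it in a class of domains with piecewise smooth boundary, and Bagapsh \cite{Ba23} constructed solutions in smooth domains by perturbing the Laplacian. The problem of describing the simply connected domains in which it is solvable is discussed by Bagapsh, Fedorovskiy and Mazalov \cite{BFM21}. Both \cite{BFM21} and \cite{Ba23} record that even the case of Jordan domains is open.

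We treat this as a free boundary problem. Harmonic measure exists on any boundary, and it takes an additional hypothesis, such as mutual absolute continuity of the measures from the two sides, to force rectifiability \cite{BCGJ89,AMTV19}. We show that for a coupled system the mere existence of a representing measure is such a hypothesis, and we identify the exact quantitative form of the conclusion.

\begin{definition}
The system $L$ \emph{splits} if $PLQ$ is diagonal for some invertible constant real matrices $P$ and $Q$. Otherwise $L$ is \emph{coupled}.
\end{definition}

A system that splits satisfies \eqref{eq:MP} in every bounded domain. The Lam\'e system $\mu\Delta+(\lambda+\mu)\nabla\dv$, with $\mu>0$ and $\lambda+2\mu>0$, is coupled whenever $\lambda+\mu\neq0$. A complex elliptic equation, viewed as a system of two real equations, is coupled unless it is a constant multiple of a real one.

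A \emph{quasidisk} will always be a bounded domain which is the image of the unit disc $\D$ under a quasiconformal map of the plane. These are the simply connected NTA domains, and their boundaries may be fractal.

\begin{definition}
A bounded simply connected domain $\Omega$ is a \emph{Bishop--Jones domain} if $\log f'\in\mathrm{BMOA}$, where $f\colon\D\to\Omega$ is conformal.
\end{definition}

By \cite[Theorem 4]{BJ94}, this is equivalent to the existence of $C$ such that every $z\in\Omega$ lies in a $C$-chord-arc subdomain $\Omega_z$ with
\begin{equation}\label{eq:BJ}
\dist(z,\partial\Omega_z)\ge \frac{d}{C},\qquad
\mathcal H^1(\partial\Omega_z)\le Cd,\qquad
\mathcal H^1(\partial\Omega_z\cap\partial\Omega)\ge \frac dC,
\end{equation}
where $d=\dist(z,\partial\Omega)$. In particular, the class is invariant under invertible real linear maps.

We say that the Dirichlet problem for $L$ is \emph{well posed} in $\Omega$ if every $g\in C(\partial\Omega;\R^M)$ is the boundary value of exactly one solution $u\in C(\ov\Omega;\R^M)$. If $E$ is a linear map on real $M\times2$ matrices, we write $\|E\|$ for its operator norm and set $L_Eu=\Delta u+\dv(E\,Du)$.

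\begin{main}\label{thm:1}
For a quasidisk $\Omega$ the following are equivalent.
\begin{enumerate}
\item $\Omega$ is a Bishop--Jones domain.
\item There are a coupled elliptic system $L$ and a constant $K$ such that \eqref{eq:MP} holds for all $z_0\in\Omega$ and all polynomial solutions $u$.
\item The Dirichlet problem in $\Omega$ is well posed for some coupled elliptic system.
\item For every $M$ there is $\varepsilon>0$ such that, if $\|E\|\le\varepsilon$, then the Dirichlet problem for $L_E$ is well posed in $\Omega$ and its solutions satisfy \eqref{eq:MP} with $K=2$.
\end{enumerate}
\end{main}

Thus \eqref{eq:BJ} is necessary for each coupled system, and no stronger condition is necessary for all of them. We do not claim that \eqref{eq:BJ} is sufficient for a given system far from the Laplacian.

The second theorem is the qualitative counterpart of Theorem \ref{thm:1}. We call a measure \emph{rectifiable} if it is carried by countably many rectifiable curves and is absolutely continuous with respect to $\mathcal H^1$.

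\begin{main}\label{thm:2}
Let $L$ be a coupled elliptic system. There is an invertible real linear map $A$, which is the identity for the Lam\'e system, with the following property. If $\Omega$ is a quasidisk and \eqref{eq:MP} holds for one point $z_0\in\Omega$, some $K$, and all polynomial solutions, then the harmonic measure of $A\Omega$ is rectifiable. Moreover, $\partial\Omega$ has tangents on a set of positive length.
\end{main}

For example, in the von Koch snowflake, and for any coupled system, the polynomial solutions that are bounded by $1$ on the boundary form an unbounded family at each interior point.

The sufficiency does not require a quasidisk. For $g$ holomorphic in $\D$, let
$\|g\|_*=\sup_{m}\|g\circ m-g(m(0))\|_{H^2}$, where $m$ ranges over the automorphisms of $\D$. This is an equivalent seminorm on $\mathrm{BMOA}$.

\begin{main}\label{thm:3}
There is $c=c(M)>0$ with the following property. Let $f$ map $\D$ conformally onto a bounded Bishop--Jones domain $\Omega$, and let $\|E\|\le c/(1+\|\log f'\|_*)$. Then every solution of $L_Eu=0$ in $\Omega$ satisfies
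\[
\sup_\Omega|u|\le2\limsup_{z\to\partial\Omega}|u(z)|.
\]
\end{main}

\subsection*{Discussion of the proofs}
The estimate \eqref{eq:MP} yields a vector valued representing measure. In Section \ref{sec:rep} we show that coupling forces a relation between its components. There are two cases, and in both we test the relation against the Bergman kernel which reproduces $f''$.

In Section \ref{sec:J} we treat multiple characteristics, as in elasticity. Here the relation is a Hankel type identity between two Cauchy transforms. After truncation by an outer function, it controls $f''/f'$ by the oscillation of bounded holomorphic functions.

In Section \ref{sec:D} we treat distinct characteristics. Here a representing measure for one complex structure is a sum of representing measures for others. We first bound $f''/f'$ on the range of scales where the harmonic measures of two structures remain comparable. This uses a pseudo-holomorphic extension, in the spirit of Dyn'kin \cite{Dy97} and of the Carleson conditions in \cite{AZ91,FKP91}. We then use the maximal theorem for $H^1$, much as in Stein's $L\log L$ theorem \cite{St69}, to show that comparability cannot be lost too many times.

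Section \ref{sec:pert} contains the estimate behind Theorem \ref{thm:3}. Trading a normal derivative for tangential ones and integrating by parts is a familiar device for coefficients with a Carleson condition; see \cite{KP01} and, for systems, \cite{DHM21}. The main theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries and notation}\label{sec:prel}

We write $|Y|$ for the length of $Y\subset\T=\partial\D$, normalized so that $|\T|=1$, and $d\xi$ for the corresponding measure. We write $dA$ for area normalized so that $\D$ has mass $1$. For $v\in\D$ we set
\[
e_v(\zeta)=\frac{1-|v|^2}{1-\bar v\zeta},\qquad d\omega_v=\frac{|e_v(\xi)|^2}{1-|v|^2}\,d\xi .
\]
Thus $|e_v|\le2$, $e_v(v)=1$, and $\omega_v$ is the harmonic measure of $\D$ with pole $v$. For Hardy spaces, outer functions and Carleson measures we refer to \cite{Ga07}.

The \emph{dyadic arcs} are $\T$ and the half-open arcs obtained from it by repeated bisection. For a dyadic arc $I$ with midpoint $\xi_I$, let
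\begin{gather*}
Q(I)=\{r\xi:\xi\in I,\ 0<1-r\le|I|\},\\
W(I)=\{r\xi:\xi\in I,\ |I|/2<1-r\le|I|\},
\end{gather*}
let $w_I=(1-\frac34|I|)\xi_I$, and let $D_I$ be the closed disc with center $w_I$ and radius $|I|/8$. The open disc with the same center and twice the radius lies in $W(I)$. We write $I\sim I'$ if $I\ne I'$ and the closures of $W(I)$ and $W(I')$ meet. Then the two arcs share an endpoint, and their lengths differ at most by a factor $2$.

A \emph{tree with top $R$} is a family $\cT$ of dyadic subarcs of $R$ which contains $R$ and contains the parent of each of its other members. Its \emph{stopping arcs} are the maximal dyadic subarcs of $R$ that are not in $\cT$.

In Sections \ref{sec:prel}--\ref{sec:D}, $\Omega$ is a quasidisk and $f\colon\D\to\Omega$ is a fixed conformal map. The constants in $\lesssim$ and $\approx$ may depend on $f$, $L$ and $K$, but not on the arcs or points involved.

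We recall some standard facts; see \cite[Chapter 5]{Po92}. The map $f$ extends to a quasiconformal map of the plane. Hence it is quasisymmetric on $\ov\D$, and $f'\in L^p(\D)$ for some $p>2$. If $Y$ is an arc, $1-|w|\approx|Y|$ and $\dist(w,Y)\lesssim|Y|$, then
\begin{equation}\label{eq:koebe}
|Y|\,|f'(w)|\approx\diam f(Y).
\end{equation}
Moreover, there is $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:growth}
|f'(r\xi)|\lesssim\Big(\frac{1-r}{1-r'}\Big)^{\kappa}|f'(r'\xi)|,\qquad 0\le r\le r'<1,\quad\xi\in\T .
\end{equation}

We define
\[
\beta(I)=|I|\sup_{W(I)}|f''/f'| .
\]
If
\begin{equation}\label{eq:carleson}
\sum_{I\subset I_0}\beta(I)^2|I|\lesssim|I_0|\qquad\text{for every dyadic arc }I_0,
\end{equation}
then $|f''/f'|^2(1-|\zeta|)\,dA$ is a Carleson measure, and so $\log f'\in\mathrm{BMOA}$.

Finally, we will use Walsh's theorem: on the closure of a Jordan domain, every continuous function which is holomorphic inside is a uniform limit of polynomials.

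\section{Estimates for holomorphic functions}

Let $s=1-\kappa\in(0,1)$ and
\[
\cK(v,\zeta)=\frac{(1-|v|)^{s-1}}{|1-\bar v\zeta|^{2+s}},\qquad
\Gamma_w(\zeta)=\frac{2\zeta}{(1-\bar w\zeta)^3}.
\]
Since $f'\in L^2(\D)$, differentiating the Bergman reproducing formula gives
\begin{equation}\label{eq:repr}
\ov{f''(w)}=\int_\D\ov{f'}\,\Gamma_w\,dA .
\end{equation}
We have $|1-\bar v\zeta|\ge\max(|v-\zeta|,1-|v|,1-|\zeta|)$. Therefore, for $d>0$,
\begin{equation}\label{eq:vol}
\int_{|1-\bar v\zeta|\le d}dA(\zeta)\lesssim d^2,\qquad
\int_{|1-\bar v\zeta|\le d}(1-|v|)^{s-1}dA(v)\lesssim d^{1+s}.
\end{equation}

\begin{lemma}\label{lem:CS}
Let $I$ be a dyadic arc, $\lambda\ge0$, and $\alpha\ge0$ a measurable function on $\D$. Assume that
\[
\lambda|f''(w)|\le\int_\D\frac{\alpha(\zeta)|f'(\zeta)|}{|1-\bar w\zeta|^3}\,dA(\zeta)\qquad\text{for all }w\in W(I).
\]
Then $\lambda^2\beta(I)^2\lesssim|I|\int_\D\alpha(\zeta)^2\cK(v,\zeta)\,dA(\zeta)$ for every $v\in W(I)$.
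\end{lemma}

\begin{proof}
Let $w\in W(I)$ and $t=1-|w|\approx|I|$. By quasisymmetry, \eqref{eq:koebe} and \eqref{eq:growth}, the image under $f$ of $\{\zeta\in\D:|1-\bar w\zeta|\le2^kt\}$ has diameter $\lesssim2^{k(1+\kappa)}t|f'(w)|$. The integral of $|f'|^2$ over this set is the area of the image. Hence
\[
\int_\D\frac{|f'(\zeta)|^2}{|1-\bar w\zeta|^{4-s}}\,dA(\zeta)\lesssim
t^{s-2}|f'(w)|^2\sum_{k\ge0}2^{k(s-2+2\kappa)}\lesssim t^{s-2}|f'(w)|^2 .
\]
By the Cauchy--Schwarz inequality,
\[
\lambda^2t^2\Big|\frac{f''(w)}{f'(w)}\Big|^2\lesssim t^s\int_\D\frac{\alpha(\zeta)^2}{|1-\bar w\zeta|^{2+s}}\,dA(\zeta).
\]
It remains to note that $|1-\bar w\zeta|\approx|1-\bar v\zeta|$ and $1-|v|\approx t$.
\end{proof}

\begin{lemma}\label{lem:H2}
If $H$ is holomorphic and $|H|\le1$ in $\D$, then for every dyadic arc $I_0$,
\[
\int_{Q(I_0)}\int_\D|H(\zeta)-H(v)|^2\,\cK(v,\zeta)\,dA(\zeta)\,dA(v)\lesssim|I_0| .
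\]
\end{lemma}

\begin{proof}
We first show that, for $F\in H^2$,
\begin{equation}\label{eq:H2}
\int_\D\int_\D|F(\zeta)-F(v)|^2\cK(v,\zeta)\,dA(\zeta)\,dA(v)\lesssim\|F\|_{H^2}^2 .
\end{equation}
By rotation invariance, the functions $\zeta^n-v^n$ are orthogonal for this measure. So it suffices to bound the left side uniformly for $F=\zeta^n$, $n\ge1$. With $d=|1-\bar v\zeta|$ we have
\[
|\zeta^n-v^n|^2\lesssim\min(1,nd)^2\big(|v|^{2n-2}+|\zeta|^{2n-2}\big).
\]
By \eqref{eq:vol} and a dyadic decomposition in $d$,
\begin{gather*}
\int\min(1,nd)^2\cK\,dA(\zeta)\lesssim n^s(1-|v|)^{s-1},\\
\int\min(1,nd)^2\cK\,dA(v)\lesssim n .
\end{gather*}
Since $\int|v|^{2n-2}(1-|v|)^{s-1}dA\lesssim n^{-s}$ and $\int|\zeta|^{2n-2}dA=1/n$, we get \eqref{eq:H2}.

Now let $e=e_{w_{I_0}}$. Then $|e|\gtrsim1$ on $Q(I_0)$, $\|e\|_{H^2}^2\approx|I_0|$, and
\[
|e(v)|\,|H(\zeta)-H(v)|\le|(eH)(\zeta)-(eH)(v)|+|e(\zeta)-e(v)| .
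\]
We conclude by applying \eqref{eq:H2} to $eH$ and to $e$.
\end{proof}

The next lemma is a version of Hall's lemma.

\begin{lemma}\label{lem:hall}
Given $K_1\ge1$ and $\eta>0$, there is $\delta\in(0,1)$ with the following property. Let $I_0$ be a dyadic arc, $w_0=w_{I_0}$, and let $q\in H^1$ satisfy $|q(w_0)|\ge1/K_1$ and $\int|q|\,d\omega_{w_0}\le K_1$. If $\cF$ is a family of disjoint dyadic subarcs of $I_0$ and $|q|\le\delta$ on $D_J$ for every $J\in\cF$, then $\sum_{\cF}|J|\le\eta|I_0|$.
\end{lemma}

\begin{proof}
We may assume that $\cF$ is finite. The function
$S(\zeta)=\int\log^+|q|\,d\omega_\zeta-\log|q(\zeta)|$
is nonnegative and superharmonic. It satisfies $S(w_0)\le K_1+\log K_1$, and $S\ge\log(1/\delta)$ on each $D_J$. Let
\[
U_J(\zeta)=\min\Big(3,\log\Big|\frac{1-\bar w_J\zeta}{\zeta-w_J}\Big|\Big)\approx\frac{(1-|\zeta|)\,|J|}{|1-\bar w_J\zeta|^2}.
\]
Then $U_J$ is harmonic off $D_J$ and vanishes on $\T$. Also $U_J(\zeta)\lesssim\omega_\zeta(J)$ and $U_J(w_0)\gtrsim|J|/|I_0|$. Thus $U=\sum_\cF U_J$ is bounded by an absolute constant $C$, and the minimum principle gives $CS\ge U\log(1/\delta)$ in $\D$. Evaluating at $w_0$ proves the lemma.
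\end{proof}

\section{Representing measures of coupled systems}\label{sec:rep}

From now on we also consider $\C^M$-valued solutions. The letter $F$ denotes a complex polynomial in one variable, and $a\cdot b=\sum_i a^ib^i$ is bilinear.

\begin{lemma}\label{lem:alg}
Let $L$ be a coupled elliptic system. After an invertible real linear change of the variable $z$, one of the following holds.
\begin{itemize}
\item[(J)] There are $a,a'\in\C^M$, $a\neq0$, such that $aF(z)$ and $a\bar zF'(z)+a'F(z)$ are solutions for every $F$.
\item[(D)] There are $a,a_1,\dots,a_n\in\C^M$ with $a=\sum_ja_j\ne0$, and invertible real linear maps $A_1,\dots,A_n$ of $\C$, none of them conformal or anticonformal, such that $aF(z)$ and $a_jF(A_jz)$ are solutions for every $F$.
\end{itemize}
For the Lam\'e system, \textup{(J)} holds with no change of variable.
\end{lemma}

\begin{proof}
Let $\ell(p)=L_{11}+pL_{12}+p^2L_{22}$. The polynomial $\det\ell$ has degree $2M$ and no real roots, and
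\begin{equation}\label{eq:plane}
L\big[aF(x+py)\big]=\ell(p)a\,F''(x+py).
\end{equation}

Suppose that the companion matrix of $L_{22}^{-1}\ell$ is not diagonalizable. Then there are a root $p$ and vectors $a\ne0$, $b$ with $\ell(p)a=0$ and $\ell(p)b+\ell'(p)a=0$. Differentiating \eqref{eq:plane} in $p$, we see that $ayF'+bF$, evaluated at $x+py$, is a solution. Take $z=x+py$ as the new variable. Since $y=(z-\bar z)/(p-\bar p)$ and $azF'(z)$ is a solution, we get (J). For the Lam\'e system this happens with $p=i$, which is a double root at which $\ell$ has rank one.

Suppose now that the companion matrix is diagonalizable. Let $p_1,\dots,p_r$ be the distinct roots in the upper half-plane, and let $V_i=\ker\ell(p_i)$. Then $\sum_i\dim V_i=M$ and $\ov{V_i}=\ker\ell(\bar p_i)$. To get (D), it suffices to write a nonzero vector of some $V_k$ as a sum of null vectors belonging to roots other than $p_k$ and $\bar p_k$. We then take $z=x+p_ky$ as the new variable.

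This is possible if the sum of the $V_i$ is not direct. So assume that $\C^M=\bigoplus_iV_i$. If $\bar b\notin V_i$ for some $b\in V_i$, then $\bar b=\sum_jb_j$ with $b_j\in V_j$ and $b_k\ne0$ for some $k\ne i$. In this case $b_k=\bar b-\sum_{j\ne k}b_j$ is the required relation.

In the remaining case each $V_i$ has a real basis. For a real vector $b\in V_i$ we have $\ell(p)b=(p-p_i)(p-\bar p_i)L_{22}b$. If these bases form the columns of $Q$, then $(L_{22}Q)^{-1}LQ$ is diagonal. This is impossible, since $L$ is coupled.
\end{proof}

The following proposition is the main step of the paper.

\begin{proposition}\label{prop:main}
Assume \textup{(J)} or \textup{(D)}, and let $K\ge1$ and $\eta\in(0,1)$. There is $C=C(f,L,K,\eta)$ with the following property. Let $I_0$ be a dyadic arc, and assume that \eqref{eq:MP} holds at $z_0=f(w_{I_0})$ for all polynomial solutions. Then there is a family $\cF$ of disjoint dyadic subarcs of $I_0$ such that
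\[
\sum_{J\in\cF}|J|\le\eta|I_0|\qquad\text{and}\qquad\sum_{I\in\cT_\cF}\beta(I)^2|I|\le C|I_0|,
\]
where $\cT_\cF$ consists of the dyadic subarcs of $I_0$ that are not contained in any member of $\cF$.
\end{proposition}

We prove it in the next two sections. Throughout them we set
\[
w_0=w_{I_0},\qquad t_0=1-|w_0|^2\approx|I_0|,\qquad e=e_{w_0},\qquad\omega_0=\omega_{w_0},
\]
and we identify measures on $\partial\Omega$ with measures on $\T$ by means of $f$.

Fix $c\in\C^M$ with $c\cdot a=1$. By \eqref{eq:MP} and the Hahn--Banach theorem, there is a $\C^M$-valued measure $\mu$ on $\partial\Omega$ with $\|\mu\|\lesssim1$ and
\begin{equation}\label{eq:mu}
c\cdot u(z_0)=\int u\cdot d\mu\qquad\text{for all complex polynomial solutions }u.
\end{equation}
Let $\nu=a\cdot\mu$. Then $\int F\,d\nu=F(z_0)$. By Walsh's theorem, $\nu$ represents evaluation at $w_0$ on the disc algebra. The theorem of F.~and M.~Riesz, after a M\"obius change of variable, gives
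\begin{equation}\label{eq:q}
\nu=q\,\omega_0,\qquad q\in H^1,\qquad q(w_0)=1,\qquad\int|q|\,d\omega_0\lesssim1 .
\end{equation}

\section{Multiple characteristics}\label{sec:J}

In this section we assume (J). Let $B(\zeta)=(\zeta-w_0)/(1-\bar w_0\zeta)$.

\begin{lemma}\label{lem:hankel}
There are holomorphic functions $q_0\in H^1$ and $q_1\in H^{1/2}$ such that $q_0(w_0)=1$, $\int(\log^+|q_0|+\log^+|q_1|)\,d\omega_0\lesssim1$, and
\begin{equation}\label{eq:hankel}
\int_\D\ov{f'}\,g\,q_0\,dA=\int_\D f'\,g\,B\,\ov{q_1}\,dA\qquad\text{for all }g\in H^\infty .
\end{equation}
\end{lemma}

\begin{proof}
Applying \eqref{eq:mu} to the solution $a\,\ov{(z-z_0)}F'+a'F$, we get
\begin{equation}\label{eq:J1}
\int\ov{(z-z_0)}\,F'\,d\nu=\int F\,d\nu',\qquad\nu'=(c\cdot a')\nu-a'\cdot\mu .
\end{equation}
Here $\|\nu'\|\lesssim1$, and $\nu'$ has total mass zero (take $F=1$). Let
\[
h(\zeta)=\int_\T\frac{\bar\xi}{1-\bar\xi\zeta}\,d\ov{\nu'}(\xi).
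\]
Then $h\in H^{1/2}$, and $h\in L^r(\D)$ for every $r<2$. If $G$ is holomorphic and $G'\in L^p(\D)$ with $p>2$, then
$G(\xi)-G(0)=\int_\D G'(\zeta)\,\xi(1-\xi\bar\zeta)^{-1}dA(\zeta)$ for $\xi\in\ov\D$. Using this for $G=F\circ f$, we can write \eqref{eq:J1} as
\[
\int_\T\ov{(f-z_0)}\,(F'\circ f)\,q\,d\omega_0=\int_\D(F'\circ f)\,f'\,\bar h\,dA .
\]
By Walsh's theorem, we may replace $F'\circ f$ by $Bg$, for any $g$ in the disc algebra. Since $d\omega_0=dB/(2\pi iB)$ on $\T$, Green's formula turns the left side into
\[
\frac1{2\pi i}\oint_\T\ov{(f-z_0)}\,g\,q\,B'\,d\zeta=\int_\D\ov{f'}\,g\,q\,B'\,dA .
\]
Here we apply the formula on smaller circles and pass to the limit, using that $q\in H^1\subset L^2(\D)$.

As $t_0B'=e^2$, we obtain \eqref{eq:hankel} with $q_0=e^2q$ and $q_1=t_0h$. It extends to $g\in H^\infty$ by dilation and dominated convergence.

The bound for $q_0$ follows from \eqref{eq:q}. Kolmogorov's weak type inequality gives $|\{|h|>\lambda\}|\lesssim1/\lambda$. Since $d\omega_0\le4t_0^{-1}d\xi$, we get $\omega_0(\{|q_1|>\lambda\})\lesssim1/\lambda$, which gives the bound for $q_1$.
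\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} in case \textup{(J)}]
Let $O$ be the outer function with $|O|=1/\max(1,|q_0|,|q_1|)$ on $\T$. Set
\[
H_1=O,\qquad H_2=Oq_0,\qquad H_3=Oq_1,\qquad\Phi=O^2q_0 .
\]
These holomorphic functions are bounded by $1$, and $|\Phi(w_0)|=|O(w_0)|^2\gtrsim1$.

Let $v,w\in\D$. We use \eqref{eq:repr}, and then \eqref{eq:hankel} with $g=\Gamma_wO$. The integrable holomorphic function $f'\Gamma_wOB$ vanishes at $0$, so its integral over $\D$ is zero. Hence
\begin{align*}
H_2(v)\,\ov{f''(w)}&=\int_\D\ov{f'}\,\Gamma_w\,\big(H_2(v)-H_2\big)\,dA\\
&\quad+\int_\D f'\,\Gamma_w\,O\,B\,\ov{\big(q_1-q_1(v)\big)}\,dA .
\end{align*}
We multiply by $O(v)$ and observe that
\begin{align*}
|O(v)O(\zeta)|\,|q_1(\zeta)-q_1(v)|&=|H_1(v)H_3(\zeta)-H_1(\zeta)H_3(v)|\\
&\le|H_3(\zeta)-H_3(v)|+|H_1(\zeta)-H_1(v)| .
\end{align*}
With $H=(H_1,H_2,H_3)$, this gives
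\[
|\Phi(v)|\,|f''(w)|\lesssim\int_\D\frac{|H(\zeta)-H(v)|\,|f'(\zeta)|}{|1-\bar w\zeta|^3}\,dA(\zeta).
\]
By Lemma \ref{lem:CS}, for every dyadic arc $I$ and every $v\in W(I)$,
\[
|\Phi(v)|^2\beta(I)^2\lesssim|I|\int_\D|H(\zeta)-H(v)|^2\cK(v,\zeta)\,dA(\zeta).
\]
We integrate over $v\in W(I)$ and use that $\int_{W(I)}|\Phi|^2dA\gtrsim|I|^2\sup_{D_I}|\Phi|^2$. Summing over $I$ and applying Lemma \ref{lem:H2}, we obtain
\[
\sum_{I\subset I_0}\beta(I)^2|I|\,\sup_{D_I}|\Phi|^2\lesssim|I_0| .
\]
Let $\delta$ be given by Lemma \ref{lem:hall} for $\Phi$ and $\eta$. The family $\cF$ of maximal dyadic arcs $J\subset I_0$ with $\sup_{D_J}|\Phi|\le\delta$ has the required properties.
\end{proof}

\section{Distinct characteristics}\label{sec:D}

In this section we assume (D). With $\nu_j=a_j\cdot\mu$ and $c_j=c\cdot a_j$, we have
\begin{equation}\label{eq:D1}
\nu=\sum_{j=1}^n\nu_j,\qquad\int F(A_jz)\,d\nu_j=c_jF(A_jz_0),\qquad\|\nu_j\|\lesssim1 .
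\end{equation}
If $A_j$ reverses orientation, we replace it by $z\mapsto\ov{A_jz}$. The second identity in \eqref{eq:D1} then holds for $\bar\nu_j$ and $\bar c_j$. So we may assume that every $A_j$ preserves orientation and that this identity holds for $\nu_j$ or for its conjugate.

Fix conformal maps $f_j\colon\D\to A_j\Omega$. They also satisfy \eqref{eq:koebe}. The map $\varphi_j=f_j^{-1}\circ A_j\circ f$ is an orientation preserving quasisymmetric homeomorphism of $\ov\D$. Hence
\[
\sigma_j(Y)=|\varphi_j(Y)|
\]
is a doubling probability measure on $\T$. We set $\rho_j(I)=\sigma_j(I)/|I|$ and
\[
\alpha_j(I)=\max_{I'\sim I}\Big|1-\frac{\rho_j(I')}{\rho_j(I)}\Big|\quad\text{if }|I|\le\tfrac1{32},\qquad\alpha_j(I)=1\quad\text{otherwise}.
\]
We also write $\alpha_j$ for the function on $\D$ that equals $\alpha_j(I)$ on $W(I)$. By doubling, $\alpha_j\lesssim1$.

\begin{lemma}\label{lem:ext}
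For every $j$ and every $w\in\D$,
\[
|f''(w)|\lesssim\int_\D\frac{\alpha_j(\zeta)|f'(\zeta)|}{|1-\bar w\zeta|^3}\,dA(\zeta).
\]
\end{lemma}

\begin{proof}
We drop the index $j$ from $A,\varphi,\sigma,\rho,\alpha$. Let $\{\chi_I\}$ be a smooth partition of unity in $\D$ with $\chi_I$ supported in the $|I|/10$-neighborhood of $W(I)$ and $|\nabla\chi_I|\lesssim1/|I|$. For $|I|\le1/16$ and $\zeta$ in this neighborhood, define
\[
g_I(\zeta)=\varphi(\xi)\,(\zeta/\xi)^{\rho(I)},
\]
where $\xi$ is an endpoint of $I$ and we use the principal branch. By the definition of $\rho(I)$, both endpoints give the same holomorphic function. Let
\[
V=\sum_{|I|\le1/16}\chi_I\cdot(f_j\circ g_I).
\]
This function is smooth in $\D$ and extends continuously to $\T$, with boundary values $f_j\circ\varphi=Af$. We claim that
\begin{equation}\label{eq:dbar}
|\bar\partial V|\lesssim\alpha\,|f'|\qquad\text{in }\D .
\end{equation}

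The boxes $W(I)$ with $|I|>1/32$ lie in a compact subset of $\D$, where the claim is clear. If $|I|\le1/32$, then on $W(I)$,
\[
\bar\partial V=\sum_{I'\sim I}\bar\partial\chi_{I'}\cdot(f_j\circ g_{I'}-f_j\circ g_I).
\]
Let $\xi$ be a common endpoint of $I$ and $I'$. For $t$ between $\rho(I)$ and $\rho(I')$, let $\zeta_t=\varphi(\xi)(\zeta/\xi)^t$. By doubling, $t\approx\rho(I)$. Therefore
\[
1-|\zeta_t|\approx\sigma(I),\qquad|\zeta_t-\varphi(\xi)|\lesssim\sigma(I),\qquad|\partial_t\zeta_t|\lesssim|I| .
\]
By \eqref{eq:koebe} for $f_j$ and for $f$,
\[
\sigma(I)|f_j'(\zeta_t)|\approx\diam Af(I)\approx|I|\,|f'(\zeta)| .
\]
Integrating in $t$, we get $|f_j\circ g_{I'}-f_j\circ g_I|\lesssim\alpha(I)|I|\,|f'|$. This proves \eqref{eq:dbar}.

Write $Az=\tau_1z+\tau_2\bar z$, where $\tau_2\ne0$ because $A$ is not conformal. By Green's formula and \eqref{eq:repr},
\[
\int_\D\bar\partial V\,\Gamma_w\,dA=\frac1{2\pi i}\oint_\T(\tau_1f+\tau_2\bar f)\,\Gamma_w\,d\zeta=\tau_2\,\ov{f''(w)} .
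\]
The lemma now follows from \eqref{eq:dbar}.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $\Lambda\ge2$ and let $\cT$ be a tree with top $R$. Assume that, for some $j$, we have $\Lambda^{-1}\le\rho_j(I)/\rho_j(R)\le\Lambda$ for all $I\in\cT$. Then
\[
\sum_{I\in\cT}\beta(I)^2|I|\le C(\Lambda)|R| .
\]
\end{lemma}

\begin{proof}
We drop the index $j$. We may assume that $\cT$ is finite, so that its stopping arcs partition $R$.

\smallskip\noindent\textbf{Step 1.} We show that $\sum_{\cT}\alpha(I)^2|I|\le C(\Lambda)|R|$.

There are boundedly many arcs with $|I|>1/32$, so these contribute $\lesssim|R|$. Suppose that $I\in\cT$ and $I\sim I'\notin\cT$. Then $I$ shares an endpoint with an arc $J$, which is $R$ or a stopping arc, and $|I|\le2|J|$. The total length of these $I$ is $\lesssim|R|$.

For the remaining arcs, let $g=\rho(J)/\rho(R)$ on each stopping arc $J$, and let $g=0$ off $R$. Then $0\le g\le2\Lambda$, and the mean $g_I$ of $g$ over $I\in\cT$ equals $\rho(I)/\rho(R)$. So it suffices to use the inequality
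\begin{equation}\label{eq:bessel}
\sum_{I\sim I'}|g_I-g_{I'}|^2|I|\lesssim\|g\|_{L^2}^2 .
\end{equation}
To check \eqref{eq:bessel}, expand $g$ in the $L^2$-normalized Haar functions $h_J$. The function $h_J$ contributes to $g_I-g_{I'}$ only if $|J|\ge|I|$ and the common endpoint of $I$ and $I'$ is an endpoint or the midpoint of $J$. There are boundedly many such $J$ in each generation. Hence, by Cauchy--Schwarz,
\[
|g_I-g_{I'}|^2|I|\lesssim\sum_J|\langle g,h_J\rangle|^2\big(|I|/|J|\big)^{1/2},
\]
where the sum runs over these $J$. Each $J$ occurs for boundedly many pairs in each generation, and \eqref{eq:bessel} follows.

\smallskip\noindent\textbf{Step 2.} Let $U=\bigcup_{I\in\cT}W(I)$. By Lemmas \ref{lem:CS} and \ref{lem:ext},
\[
\sum_{I\in\cT}\beta(I)^2|I|\lesssim\int_\D\alpha(\zeta)^2\int_U\cK(v,\zeta)\,dA(v)\,dA(\zeta).
\]
From \eqref{eq:vol} we get
\begin{equation}\label{eq:tails}
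\begin{split}
\int_{|1-\bar v\zeta|\ge d}\cK\,dA(v)&\lesssim d^{-1},\\
\int_{|1-\bar v\zeta|\ge d}\cK\,dA(\zeta)&\lesssim(1-|v|)^{s-1}d^{-s}.
\end{split}
\end{equation}
The first bound, with $d=1-|\zeta|$, shows that the points $\zeta\in U$ contribute $\lesssim\sum_\cT\alpha(I)^2|I|$. This is controlled by Step 1.

For the other points we only use $\alpha\lesssim1$. Let $d_J(\cdot)$ be the distance to the set of endpoints of an arc $J$. If $\zeta\in Q(J)$ and $v\notin Q(J)$, then $|1-\bar v\zeta|\gtrsim d_J(\zeta)$. So, by the first bound in \eqref{eq:tails}, the box $Q(J)$ of a stopping arc contributes
\[
\lesssim\int_{Q(J)}d_J(\zeta)^{-1}dA(\zeta)\lesssim|J| .
\]
Similarly, if $v\in Q(R)$ and $\zeta\notin Q(R)$, then $|1-\bar v\zeta|\gtrsim d_R(v)$. By the second bound, these $\zeta$ contribute
\[
\lesssim\int_{Q(R)}(1-|v|)^{s-1}d_R(v)^{-s}\,dA(v)\lesssim|R| .
\]
Adding the contributions completes the proof.
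\end{proof}

The relation $\nu=\sum_j\nu_j$ is used only in the next lemma.

\begin{lemma}\label{lem:sparse}
Let $\cS$ be a family of dyadic subarcs of $I_0$. Assume that there are disjoint Borel sets $E_J\subset J$, $J\in\cS$, with $\sigma_j(E_J)\ge\sigma_j(J)/2$ for all $j$. Then
\[
\sum_{J\in\cS}|J|\,\sup_{D_J}|q|\lesssim|I_0| .
\]
\end{lemma}

\begin{proof}
By quasisymmetry, there is $\gamma\in(0,1)$ such that, for every $j$, every arc $Y$ and all $\xi,\xi'\in Y$,
\begin{equation}\label{eq:holder}
\frac{|\xi-\xi'|}{|Y|}\lesssim\Big(\frac{|\varphi_j(\xi)-\varphi_j(\xi')|}{\sigma_j(Y)}\Big)^\gamma .
\end{equation}
A \emph{bump} on an arc $Y$ (possibly $Y=\T$) is a complex function $\psi$ on $\T$ which vanishes off $Y$ and satisfies $|\psi|\le1$ and $|\psi(\xi)-\psi(\xi')|\le(|\xi-\xi'|/|Y|)^\gamma$. For a measure $\lambda$ on $\T$, let
\[
\cM\lambda(\xi)=\sup\Big\{\frac1{|Y|}\Big|\int\psi\,d\lambda\Big|:\ \xi\in Y,\ \psi\text{ is a bump on }Y\Big\}.
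\]
Note that $\cM\bar\lambda=\cM\lambda$.

We have $\|\cM h\|_{L^1}\lesssim\|h\|_{L^1}$ for holomorphic $h\in H^1$ with $h(0)=0$. Indeed, by the atomic decomposition \cite{CW77}, it suffices to consider a function $h$ with mean zero, supported in an arc $Z$ and bounded by $1/|Z|$. Then $\cM h\le1/|Z|$ everywhere, and $\cM h\lesssim|Z|^\gamma\dist(\cdot,Z)^{-1-\gamma}$ off $3Z$.

Let $\lambda_j$ be the image of $\nu_j$ under $\varphi_j$. By \eqref{eq:D1} and the theorems of Walsh and of F.~and M.~Riesz, $\lambda_j$ or $\bar\lambda_j$ has the form $c_j'\,\omega_{\varphi_j(w_0)}+h_j\,d\xi$. Here $|c_j'|\lesssim1$, $h_j\in H^1$, $h_j(0)=0$ and $\|h_j\|_{L^1}\lesssim1$. By quasisymmetry, $1-|\varphi_j(w_0)|\approx\sigma_j(I_0)$, so the density of $\omega_{\varphi_j(w_0)}$ is $\lesssim1/\sigma_j(I_0)$. Therefore
\begin{equation}\label{eq:max}
\int_{\varphi_j(I_0)}\cM\lambda_j\,d\xi\lesssim1 .
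\end{equation}

Let $J\in\cS$ and $v\in D_J$, and let $N$ be a large fixed integer. The Poisson formula for $q\,e_v^N$ at $v$ and \eqref{eq:q} give
\[
\frac{1-|v|^2}{t_0}\,q(v)=\int u\,d\nu=\sum_{j=1}^n\int u\,d\nu_j,\qquad u=e_v^N\,\frac{|e_v|^2}{|e|^2}.
\]
Since $J\subset I_0$, we have $|e_v|\lesssim|e|$. Hence, on $\T$,
\[
|u|+|J|\,|u'|\lesssim\Big(1+\frac{\dist(\cdot,J)}{|J|}\Big)^{-N}.
\]
Let $Y_k$ be the arc concentric with $J$ of length $\min(2^{k+1}|J|,1)$. With a partition of unity we write $u=\sum_{k\ge0}u_k$, where $u_k$ is supported in $Y_k$ and $|u_k|+|Y_k||u_k'|\lesssim2^{-(N-1)k}$. By \eqref{eq:holder}, $u_k\circ\varphi_j^{-1}$ is $C2^{-(N-1)k}$ times a bump on $\varphi_j(Y_k)$. If $N$ is large in terms of the doubling constants, then
\begin{align*}
\Big|\int u\,d\nu_j\Big|&\lesssim\sum_{k\ge0}2^{-(N-1)k}\sigma_j(Y_k)\inf_{\varphi_j(J)}\cM\lambda_j\\
&\lesssim\sigma_j(J)\inf_{\varphi_j(J)}\cM\lambda_j\le2\int_{\varphi_j(E_J)}\cM\lambda_j\,d\xi .
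\end{align*}
We take the supremum over $v\in D_J$, sum over $J$ and $j$, and apply \eqref{eq:max}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} in case \textup{(D)}]
Let $\Lambda\ge2$ be a constant to be chosen. For a dyadic arc $R$, let $\cT_j(R)$ be the largest tree with top $R$ on which $\Lambda^{-1}\le\rho_j(I)/\rho_j(R)\le\Lambda$. Let $\cT(R)=\bigcup_j\cT_j(R)$. By Lemma \ref{lem:tree},
\begin{equation}\label{eq:TR}
\sum_{I\in\cT(R)}\beta(I)^2|I|\le nC(\Lambda)|R| .
\end{equation}
We call a stopping arc $J$ of $\cT(R)$ \emph{good} if $\rho_j(J)\le\rho_j(R)/2$ for all $j$, and \emph{bad} otherwise.

We claim that the bad stopping arcs of $\cT(R)$ have total length at most $3n|R|/\Lambda$. Fix $j$, and consider those with $\rho_j(J)>\rho_j(R)/2$. Each of them lies in a stopping arc $J'$ of $\cT_j(R)$. The arcs $J'$ with $\rho_j(J')>\Lambda\rho_j(R)$ have total length at most $|R|/\Lambda$. The arcs $J'$ with $\rho_j(J')<\rho_j(R)/\Lambda$ have total $\sigma_j$-measure at most $\rho_j(R)|R|/\Lambda$. Hence the arcs $J$ inside the latter have total length at most $2|R|/\Lambda$. The claim follows.

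Let $\cS_0=\{I_0\}$, and let $\cS_{k+1}$ consist of the good stopping arcs of the trees $\cT(R)$, $R\in\cS_k$. For each $j$, the good stopping arcs of $\cT(R)$ have total $\sigma_j$-measure at most $\sigma_j(R)/2$. Let $E_R$ be the part of $R$ that they do not cover. Then Lemma \ref{lem:sparse} applies to $\bigcup_k\cS_k$, and so
\begin{equation}\label{eq:gen}
\sum_{k\ge0}\sum_{J\in\cS_k}|J|\sup_{D_J}|q|\le C_1|I_0|,
\end{equation}
where $C_1$ does not depend on $\Lambda$.

Let $\delta$ be given by Lemma \ref{lem:hall} for $q$ and $\eta/4$. If the arcs of $\cS_k$ have total length at least $\eta|I_0|/2$, then they contribute at least $\delta\eta|I_0|/4$ to \eqref{eq:gen}. The total length of $\cS_k$ is nonincreasing in $k$. So, if we fix an integer $k_0>4C_1/(\delta\eta)$, the total length of $\cS_{k_0}$ is less than $\eta|I_0|/2$.

Now we choose $\Lambda=6nk_0/\eta$. Let $\cF$ consist of $\cS_{k_0}$ and the bad stopping arcs of the trees $\cT(R)$ with $R\in\cS_k$, $k<k_0$. These arcs are disjoint, and their total length is at most $\eta|I_0|$. Every arc of $\cT_\cF$ belongs to one of these trees. By \eqref{eq:TR}, $\sum_{\cT_\cF}\beta(I)^2|I|\le k_0nC(\Lambda)|I_0|$.
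\end{proof}

\section{Perturbations of the Laplacian}\label{sec:pert}

In this section the implicit constants depend only on $M$, and integrals over planar domains are taken with respect to Lebesgue measure.

\begin{lemma}\label{lem:pert}
Let $\Omega'$ be a Jordan domain with analytic boundary, and let $g\colon\D\to\Omega'$ be conformal. Assume that $b\ge1$ and $\|\log g'-\log g'(0)\|_{H^2}\le b$. Let $u$ solve $L_Eu=0$ in a neighborhood of $\ov{\Omega'}$, where $\|E\|\le\varepsilon$ and $\varepsilon b$ is sufficiently small. Then
\[
|u(g(0))|\le\max_{\partial\Omega'}|u|+C\varepsilon b\max_{\ov{\Omega'}}|u| .
\]
\end{lemma}

\begin{proof}
Let $z_0=g(0)$, let $G=-\frac1{2\pi}\log|g^{-1}|$ be the Green function, and let $\omega$ be the harmonic measure with pole $z_0$. Set $\mathbf n=\nabla G/|\nabla G|$ and
\[
N=\max_{\ov{\Omega'}}|u|,\qquad\mathcal E=\int_{\Omega'}G|Du|^2,\qquad\mathcal J=\int_{\Omega'}G|Du|\,|D\mathbf n| .
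\]
Both integrals are conformally invariant, and $|D(\mathbf n\circ g)|=|1/\zeta+g''/g'|$. On $\{|\zeta|\le1/2\}$, interior estimates and Koebe's theorem give $|D(u\circ g)|\lesssim N$ and $|g''/g'|\lesssim1$. On $\{|\zeta|>1/2\}$ we use Cauchy--Schwarz and the Littlewood--Paley identity for $\log g'$. We obtain
\begin{equation}\label{eq:Jest}
\mathcal J\lesssim N+b\sqrt{\mathcal E}.
\end{equation}

Let $\mathsf R$ be the rotation by a right angle. The rows of the matrices
\[
X=Du+E\,Du,\qquad Y=Du\,\mathsf R
\]
are divergence free, and $Du=(Du\,\mathbf n)\otimes\mathbf n+(Y\mathbf n)\otimes\mathsf R\mathbf n$. Define $M\times M$ matrices by $Sp=E(p\otimes\mathbf n)\mathbf n$ and $Tp=E(p\otimes\mathsf R\mathbf n)\mathbf n$. Then
\[
(E\,Du)\mathbf n=S\big(X\mathbf n-(E\,Du)\mathbf n\big)+TY\mathbf n .
\]
Solving for $(E\,Du)\mathbf n$, we find
\[
(E\,Du)\nabla G=P(\mathbf n)X\nabla G+Q(\mathbf n)Y\nabla G,
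\]
where $P=(I+S)^{-1}S$ and $Q=(I+S)^{-1}T$ have $C^1$ norms $\lesssim\varepsilon$ as functions on the unit circle.

Let $\psi$ be a smooth $\R^M$-valued function on $\ov{\Omega'}$. We pair the last identity with $\psi$ and integrate by parts, moving the derivative off $G$. There are no boundary terms, because $G=0$ on $\partial\Omega'$ and the singularity of $G$ at $z_0$ is logarithmic. Since $X$ and $Y$ are divergence free, we get
\begin{equation}\label{eq:ibp}
\Big|\int_{\Omega'}\psi\cdot(E\,Du)\nabla G\Big|\lesssim\varepsilon\int_{\Omega'}G|Du|\big(|D\psi|+|\psi||D\mathbf n|\big).
\end{equation}
On the other hand, testing the equation with $G\psi$ gives
\begin{equation}\label{eq:test}
\int_{\Omega'}G\,X:D\psi+\int_{\Omega'}\psi\cdot Du\,\nabla G+\int_{\Omega'}\psi\cdot(E\,Du)\nabla G=0 .
\end{equation}
We also recall that $\int_{\Omega'}\nabla h\cdot\nabla G=h(z_0)-\int h\,d\omega$ for smooth $h$.

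Take $\psi=u$ in \eqref{eq:test}. The middle term equals $\frac12\big(|u(z_0)|^2-\int|u|^2d\omega\big)$. By \eqref{eq:ibp},
\[
(1-\varepsilon)\mathcal E\le\tfrac12N^2+C\varepsilon(\mathcal E+N\mathcal J).
\]
Together with \eqref{eq:Jest} and the smallness of $\varepsilon b$, this gives $\mathcal E\lesssim N^2$, and hence $\mathcal J\lesssim bN$. Finally, taking $\psi$ constant in \eqref{eq:test} and \eqref{eq:ibp}, we obtain
\[
\Big|u(z_0)-\int u\,d\omega\Big|\lesssim\varepsilon\mathcal J\lesssim\varepsilon bN .\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:3}}
Let $0<r<1$ and $\Omega_r=f(r\D)$. Every conformal map of $\D$ onto $\Omega_r$ has the form $g=f\circ(rm)$, where $m$ is an automorphism of $\D$. Then $\log g'=(\log f')\circ(rm)+\log m'+\log r$. The norms $\|\log m'-\log m'(0)\|_{H^2}$ are uniformly bounded. So Littlewood's subordination theorem gives
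\[
\|\log g'-\log g'(0)\|_{H^2}\le\|\log f'\|_*+C .
\]
If $c$ is small enough, Lemma \ref{lem:pert} applies at every point of $\Omega_r$ and yields
\[
\max_{\ov{\Omega_r}}|u|\le\max_{\partial\Omega_r}|u|+\tfrac12\max_{\ov{\Omega_r}}|u| .
\]
We absorb the last term and let $r\to1$. \qed

\subsection{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}

\begin{proof}[Proof of Theorem \ref{thm:1}]
(1)$\Rightarrow$(4). Theorem \ref{thm:3} gives the maximum principle and uniqueness. By uniform approximation, it suffices to prove existence for data $g\in C^\infty(\R^2;\R^M)$.

The Lax--Milgram theorem gives $v\in W^{1,2}_0(\Omega)$ with $L_E(g+v)=0$, and we extend $v$ by zero. The exterior of a quasidisk has uniformly positive density at the points of $\partial\Omega$. Hence the inequalities of Caccioppoli and Sobolev--Poincar\'e, together with Gehring's lemma, show that $v\in W^{1,p}(\R^2)$ for some $p>2$; see \cite[Chapter 6]{Gi03}. So $v$ is continuous and vanishes on $\partial\Omega$.

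(4)$\Rightarrow$(3). Take the Lam\'e system with $\mu=1$ and with $\lambda+1\ne0$ sufficiently small.

(3)$\Rightarrow$(2). The solutions form a closed subspace of $C(\ov\Omega;\R^M)$, and restriction to $\partial\Omega$ maps it bijectively onto $C(\partial\Omega;\R^M)$. By the open mapping theorem, the inverse is bounded.

(2)$\Rightarrow$(1). Invertible real linear maps preserve quasidisks, the estimate \eqref{eq:MP}, and the condition \eqref{eq:BJ}. By Lemma \ref{lem:alg}, we may therefore assume (J) or (D). Proposition \ref{prop:main}, with $\eta=1/2$, now applies to every dyadic arc with the same constant $C$.

Given $I_0$, we apply it to $I_0$, then to each arc of the resulting family $\cF$, and so on. The arcs obtained at step $k$ have total length at most $2^{-k}|I_0|$, and every dyadic subarc of $I_0$ belongs to one of the resulting trees. Hence
\[
\sum_{I\subset I_0}\beta(I)^2|I|\le C\sum_{k\ge0}2^{-k}|I_0| .
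\]
This is \eqref{eq:carleson}, and so $\log f'\in\mathrm{BMOA}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $A$ be the change of variable in Lemma \ref{lem:alg}. Replacing $\Omega$ by $A\Omega$, we may assume (J) or (D). We choose $f$ so that $f(w_\T)=z_0$, and we apply Proposition \ref{prop:main} with $I_0=\T$ and an arbitrary $\eta$.

For $\xi\in\T$, consider the Stolz angle $\mathcal C(\xi)=\{\zeta:|\zeta-\xi|<2(1-|\zeta|)\}$. It meets $W(I)$ only if $\xi\in3I$. If $\xi\notin Z:=\bigcup_{J\in\cF}3J$, then all such arcs $I$ belong to $\cT_\cF$. Therefore
\[
\int_{\T\setminus Z}\int_{\mathcal C(\xi)}|f''/f'|^2\,dA\,d\xi\lesssim\sum_{I\in\cT_\cF}\beta(I)^2|I|<\infty .
\]
Since $|Z|\le3\eta$ and $\eta$ is arbitrary, the area integral of $\log f'$ is finite almost everywhere. By the Marcinkiewicz--Zygmund--Spencer theorem, $\log f'$ has finite nontangential limits almost everywhere; see \cite[Chapter X]{GM05}.

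Consequently, up to a null set, $\T$ is a countable union of compact sets with $f'$ bounded on the sawtooth domain over each of them. The images of these sawtooth domains have rectifiable boundaries. By the theorem of F.~and M.~Riesz in these subdomains, the harmonic measure of $\Omega$ is rectifiable; see \cite[Chapter VI]{GM05}.

Finally, let $\xi$ be a point where $\log f'$ has a finite nontangential limit, and extend $f$ quasiconformally to the plane. The maps $\zeta\mapsto r^{-1}(f(\xi+r\zeta)-f(\xi))$ form a normal family as $r\to0$. Each limit equals $f'(\xi)\zeta$ on the closed half-plane tangent to $\D$ at $\xi$, translated to the origin. So $\partial\Omega$ has a tangent at $f(\xi)$. These points have full harmonic measure, and hence positive length. Both tangency and positivity of length are preserved by $A^{-1}$.
\end{proof}

\end{document}
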